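\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sn}[1]{\mathcal{S}_{#1}}
\newcommand{\MH}{\widetilde{H}}
\newcommand{\BPF}{\mathcal{BPF}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\dinv}{\mathrm{dinv}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}

\title{A valley formula and Schur positivity for all Delta operators}
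\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The valley version of the Extended Delta Conjecture, proposed by Qiu and Wilson and recently proved by Bai, Gu, Lin, Qiu and Zhang, is a combinatorial formula for $\Delta'_{e_k}\Delta_{h_r}e_n$. We prove a valley formula for $\Delta'_f e_n$ for \emph{every} symmetric function $f$. It is a positive $q,t$-enumeration when $f$ is any product of elementary and homogeneous symmetric functions, and also when $f$ is a hook Schur function, which answers a question of Qiu and Wilson. We then prove that $\Delta'_{s_\lambda}e_n$, and hence $\Delta_{s_\lambda}e_n$, is Schur positive for every partition $\lambda$.
\end{abstract}

\section{Introduction}

By a theorem of Haiman \cite{Haiman}, the diagonal harmonics of $\Sn{n}$ have bigraded Frobenius characteristic $\nabla e_n$. The \emph{Shuffle Theorem}, conjectured in \cite{HHLRU} and proved by Carlsson and Mellit \cite{CM}, expands this symmetric function over parking functions. Haglund, Remmel and Wilson \cite{HRW} proposed two generalizations to $\Delta'_{e_k}e_n$, the \emph{rise} and \emph{valley} versions of the \emph{Delta Conjecture}, and they extended the rise version to $\Delta'_{e_k}\Delta_{h_r}e_n$. The rise version was proved by D'Adderio and Mellit \cite{DM}, and its extension by Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS}.

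Qiu and Wilson \cite{QW} conjectured the following extension of the valley version and proved it when $q$ or $t$ is $0$. Bai, Gu, Lin, Qiu and Zhang \cite{BGLQZ} recently proved it in full, by establishing the Theta Conjecture of Interdonato and Iraci \cite{II} and applying a reduction from \cite{IVW}. The notation is explained in Section 2.

\begin{theorem}[Bai, Gu, Lin, Qiu and Zhang]\label{thm:known}
For $n>k\ge0$ and $r\ge 0$,
\[
\Delta'_{e_k}\Delta_{h_r}e_n=\sum_{(P,V)}t^{\area(P)}q^{\dinv^-(P,V)}X^P,
\]
summed over parking functions $P$ with $n$ cars and $r$ blank valleys, and sets $V$ of $n-k-1$ contractible valleys of $P$.
\end{theorem}

Much less has been known about $\Delta'_fe_n$ for other $f$. There are formulas at $t=0$ \cite{HRS,GLRY} and at $t=1$ \cite{IR,BHIR}. The last problem in \cite{QW} asks for a conjectural $q,t$-formula when $f$ is a Schur function of hook shape. Our first theorem treats all $f$ at once. It uses the set $\BPF_{n,m}$ of \emph{boxed parking functions}, each of which carries an LLT polynomial $G_P$ of degree $m$.

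\begin{theorem}\label{thm:main}
For every $n\ge1$ and every symmetric function $f$ homogeneous of degree $m\geq 0$,
\[
\Delta'_fe_n=\Val_{n,f}[X;q,t]:=\sum_{P\in\BPF_{n,m}}t^{\area(P)}q^{\dinv(P)}\,\langle G_P,\omega f\rangle\,X^P .
\]
\end{theorem}

At $f=e_k$ this is the valley version of the Delta Conjecture. It also gives explicit positive formulas for $\Delta'_{e_k}\Delta_{h_r}e_n$, for arbitrary products of such operators, and for hooks. Our formula for $\Delta'_{e_k}\Delta_{h_r}e_n$ uses boxes where Theorem \ref{thm:known} uses blank valleys. We neither use nor reprove the blank valley formula for $r>0$.

The Schur positivity of $\Delta_{s_\lambda}e_n$ is a conjecture that goes back to Bergeron, Garsia, Haiman and Tesler \cite{BGHT} and to Haiman \cite{Haiman}, whose vanishing theorem gives the positivity of $\Delta_{s_\lambda}\nabla e_n$. Our second theorem proves it in a stronger form.

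\begin{theorem}\label{thm:schur}
For every $n\geq 1$ and all partitions $\lambda$ and $\mu\vdash n$,
\[
\langle\Delta'_{s_\lambda}e_n,s_\mu\rangle\in\mathbb N[q,t]
\qquad\text{and}\qquad
\langle\Delta_{s_\lambda}e_n,s_\mu\rangle\in\mathbb N[q,t].
\]
Moreover, the terms of $\Val_{n,s_\lambda}$ with any prescribed multiset of row areas sum to a Schur positive symmetric function.
\end{theorem}

Both proofs start from Mellit's count of vector bundles with nilpotent endomorphisms \cite{Mellit}. Carlsson and Mellit \cite{CM2} applied that count to the operator $\nabla$, and our approach follows theirs in spirit. We realize $\Delta'_f$ by Hecke modifications of a quotient bundle of rank $n-1$.

Section 2 collects the background. Section 3 introduces boxed parking functions and works out special cases of Theorem \ref{thm:main}. In Section 4 we express $\Delta'_{e_\nu}e_n$ as a count over a finite field, and in Section 5 we evaluate this count to prove Theorem \ref{thm:main}. Section 6 proves Theorem \ref{thm:schur} by Springer theory. Section 7 lists some open problems.

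\section{Background}

We follow \cite{Mac,Hagbook} for symmetric functions, and $\langle\,,\rangle$ is the Hall inner product. We write $(u;q)_d=\prod_{i=0}^{d-1}(1-uq^i)$, and $\eta(\beta)=\sum_i\binom{\beta_i}{2}$ for a composition $\beta$. Let $a,l,a',l'$ be the arm, leg, coarm and coleg of a cell of $\mu\vdash n$, and set
\[
B_\mu=\sum_{c\in\mu}q^{a'}t^{l'},\qquad
\Pi_\mu=\prod_{c\in\mu,\ c\ne(0,0)}(1-q^{a'}t^{l'}),\qquad
w_\mu=\prod_{c\in\mu}(q^a-t^{l+1})(t^l-q^{a+1}).
\]
The Delta operators act on modified Macdonald polynomials by $\Delta_f\MH_\mu=f[B_\mu]\MH_\mu$ and $\Delta'_f\MH_\mu=f[B_\mu-1]\MH_\mu$. Thus
\begin{equation}\label{eq:unprime}
\Delta_{s_\lambda}=\sum_{\kappa:\ \lambda/\kappa\text{ is a horizontal strip}}\Delta'_{s_\kappa}.
\end{equation}
We need two standard identities \cite[Chapter 2]{Hagbook}:
\begin{equation}\label{eq:mac}
e_n=\sum_{\mu\vdash n}\frac{(1-q)(1-t)B_\mu\Pi_\mu}{w_\mu}\MH_\mu,
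\qquad
\langle\MH_\mu,e_kh_{n-k}\rangle=e_k[B_\mu].
\end{equation}

For $D\subseteq[n-1]$, let $F_D$ be the fundamental quasisymmetric function. Call $D$ \emph{$\beta$-full} if it contains every element of $[n-1]$ that is not a partial sum of $\beta$. Since $\omega$ complements descent sets, a symmetric function $g$ of degree $n$ satisfies
\begin{equation}\label{eq:super}
g=\sum_Dc_DF_D\iff\langle g,e_\beta\rangle=\sum_{D\ \beta\text{-full}}c_D\ \text{ for all compositions $\beta$ of $n$.}
\end{equation}

A \emph{parking function} $P$ is a sequence of rows $(a_i,\ell_i)$ with areas $a_i\geq 0$ and labels $\ell_i\geq 1$, such that $a_1=0$ and $a_i\le a_{i-1}+1$, with $\ell_{i-1}<\ell_i$ in the case of equality. Set $\area(P)=\sum a_i$ and $X^P=\prod x_{\ell_i}$. Row $i\geq 2$ is a \emph{contractible valley} if $a_i<a_{i-1}$, or if $a_i=a_{i-1}$ and $\ell_{i-1}<\ell_i$. Let $d_i$ count the $j>i$ such that either $a_i=a_j$ and $\ell_i<\ell_j$, or $a_i=a_j+1$ and $\ell_i>\ell_j$. For a set $V$ of contractible valleys, $\dinv^-(P,V)=\sum_{i\notin V}d_i-|V|$. \emph{Blank valleys} are additional rows, other than the first, with label $0$ and weight $x_0=1$.

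Now let $\F=\F_q$, and let $N$ be a nilpotent operator on $\F^n$. A \emph{flag of type $\beta$} is a chain $\F^n=F_1\supseteq F_2\supseteq\cdots$ with $\dim F_\ell/F_{\ell+1}=\beta_\ell$. It is \emph{stable} if $NF_\ell\subseteq F_\ell$ for all $\ell$, and \emph{strict} if $NF_\ell\subseteq F_{\ell+1}$ for all $\ell$. Let $S_N[X]$ be the symmetric function in which the coefficient of $x^\beta$ counts the stable flags of type $\beta$. The theory of the Hall algebra (\cite[III.3]{Mac}, \cite[Section 2]{Mellit}) gives
\begin{equation}\label{eq:hall}
\langle S_N,e_\beta\rangle=q^{\eta(\beta)}\,\#\{\text{strict flags of type }\beta\},
\qquad
\langle S_N,e_kh_{n-k}\rangle=q^{\binom k2}\qbinom{\dim\ker N}{k}.
\end{equation}

A vector bundle on $\mathbb P^1$ is \emph{nonpositive} if it is isomorphic to $\bigoplus_i\cO(-a_i)$ with all $a_i\ge0$. We write $E_\xi$ for the fiber of $E$ at $\xi$, and $\theta(\xi)$ for the map induced on fibers by a bundle map $\theta$. Put
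\[
I(\Phi)=\sum_E\frac{t^{-\deg E}}{|\Aut E|}\sum_\theta\Phi(E,\theta),
\]
where $E$ runs over isomorphism classes of nonpositive bundles of rank $n$ over $\F$, and $\theta$ over the nilpotent endomorphisms of $E$.

\begin{theorem}[Mellit {\cite[Section 5]{Mellit}}]\label{thm:mellit}
For distinct points $\xi_1,\dots,\xi_s\in\mathbb P^1(\F)$, as power series in $t$,
\[
I\Big(\prod_jS_{\theta(\xi_j)}[X_j]\Big)=(-1)^n\sum_{\mu\vdash n}\frac{\prod_j\MH_\mu[X_j;q,t]}{w_\mu}.
\]
\end{theorem}

Throughout, $q$ is a sufficiently large prime power whenever it is the size of a field. This is enough, because in each identity below the coefficient of a power of $t$ is a rational function of $q$.

\section{Boxed parking functions}

\subsection{Definitions}

A \emph{boxed parking function} $P\in\BPF_{n,m}$ is a sequence of $n$ rows $(a_i,\ell_i,b_i)$ of integers, with $a_i,b_i\ge0$, $\ell_i\ge1$, $a_1=b_1=0$ and $\sum b_i=m$, such that for every $i\geq 2$,
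\begin{equation}\label{eq:bpf}
a_i-b_i<a_{i-1},\qquad\text{or}\qquad a_i-b_i=a_{i-1}\ \text{ and }\ \ell_{i-1}<\ell_i .
\end{equation}
We define $\area(P)$ and $X^P$ as before. Inequalities of this kind occur in the $t=1$ formulas of \cite{IR,BHIR}.

The \emph{reading order} starts with row $1$ and lists the other rows by increasing $a_i-b_i$, breaking ties by increasing $i$. The \emph{standardization} $\sigma\in\Sn n$ numbers the rows by increasing label, with equal labels numbered against the reading order. Set
\[
p_i^+=a_i+1-\frac{\sigma_i}{n+1},\qquad p_i^-=p_i^+-b_i .
\]
Row $i$ carries $b_i$ \emph{boxes} $u$, whose heights $\hgt(u)$ are $p_i^-+1,\dots,p_i^+$. Define
\[
\dinv(P)=\#\{(i,j):2\le i<j,\ p_j^-<p_i^-<p_j^+\}+\#\{u:\hgt(u)<p_1^+\}.
\]
A \emph{filling} $T$ puts a positive integer in each box, strictly increasing with height within each row. Let
\[
\inv(T)=\#\{(u,u'):0<\hgt(u)-\hgt(u')<1,\ T(u)>T(u')\},\qquad
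G_P[W]=\sum_Tq^{\inv(T)}\prod_uw_{T(u)} .
\]
This is the LLT polynomial of a tuple of columns, so it is symmetric \cite[Section 3]{HHL}.

For example, two elements of $\BPF_{3,2}$ have all labels equal to $1$, and both have dinv $0$. One has $a=(0,0,0)$, $b=(0,1,1)$ and $G_P=s_2+qs_{11}$. The other has $a=(0,1,0)$, $b=(0,2,0)$ and $G_P=s_{11}$. Theorem \ref{thm:main} therefore gives $\langle\Delta'_{e_2}e_3,h_3\rangle=1$ and $\langle\Delta'_{h_2}e_3,h_3\rangle=q+t$.

\subsection{Special cases of Theorem \ref{thm:main}}

A filling is \emph{standard} if it is a bijection onto $[m]$. Its \emph{height word} lists the heights of the boxes containing $1,\dots,m$.

\begin{corollary}\label{cor:special}
Each function below equals $\sum t^{\area(P)}q^{\dinv(P)+\inv(T)}X^P$, summed over boxed parking functions $P$ with $n$ rows and standard fillings $T$ of $P$ whose height word is as described.
\begin{enumerate}
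\item[(a)] For $\Delta'_{h_\rho}\Delta'_{e_\nu}e_n$: a concatenation of increasing words of lengths $\rho_1,\rho_2,\dots$ and decreasing words of lengths $\nu_1,\nu_2,\dots$.
\item[(b)] For $\Delta'_{e_k}\Delta_{h_r}e_n$: an increasing word of length at most $r$ followed by a decreasing word of length $k$.
\item[(c)] For $\Delta'_{s_{(j,1^{m-j})}}e_n$: a word of length $m$ that increases up to its $j$th letter and decreases from there on.
\end{enumerate}
\end{corollary}

\begin{proof}
Standardizing fillings gives $G_P=\sum_Tq^{\inv(T)}F_{D(T)}$, where $T$ is standard and $D(T)$ is the ascent set of its height word. Part (a) follows by superization \cite[Section 4]{HHL}, and (b) follows from (a) and \eqref{eq:unprime}. For (c), the coefficient of $F_{[j-1]}$ in a symmetric function $g$ of degree $m$ is $\langle g,\omega s_{(j,1^{m-j})}\rangle$.
\end{proof}

If $\lambda$ is a hook, then every $\kappa$ in \eqref{eq:unprime} is a hook or is empty. So (c) also gives a positive formula for $\Delta_{s_\lambda}e_n$, as requested in \cite{QW}.

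\begin{proposition}
$\Val_{n,e_k}$ is the sum in Theorem \ref{thm:known} for $r=0$.
\end{proposition}

\begin{proof}
Here $\langle G_P,h_k\rangle$ is $1$ if every $b_i\le1$, and $0$ otherwise. By \eqref{eq:bpf}, such a $P$ is a parking function together with a set $V=\{i\geq 2:b_i=0\}$ of $n-k-1$ contractible valleys. Put $\pi_i=a_i+1/(\ell_i+1)$ and $A(y)=\{j\notin V:y<\pi_j<y+1\}$. The standardization rule makes ties between equal labels contribute nothing to $\dinv(P)$. Hence both $\dinv(P)$ and $\dinv^-(P,V)$ count the pairs $i<j$ outside $V$ with $0<\pi_i-\pi_j<1$. In addition, a row $i\in V$ contributes to $\dinv(P)$ the number of rows of $A(\pi_i)$ after it. It contributes to $\dinv^-(P,V)$ the number of rows of $A(\pi_i)$ before it, minus one.

Starting from row $1$, build $P$ by inserting rows in increasing order of $\pi_i-b_i$, taking rows of $V$ first in a tie. A row outside $V$ is always inserted directly after a row outside $V$. The rows of $V$ with $\pi_i=y$ are inserted directly after the members of an arbitrary subset of $A(y)$ of the right size. Reflecting each of these subsets in the linear order of $A(y)$ is a bijection that exchanges the two contributions.
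\end{proof}

\section{A counting formula for $\Delta'_{e_\nu}e_n$}

\subsection{Local factors}

Let $d_\xi=\dim\ker\theta(\xi)\ge1$. By \eqref{eq:mac} and \eqref{eq:hall}, we can specialize one alphabet in Theorem \ref{thm:mellit} so that its factor becomes $(u;q)_{d_\xi}$ on the left and $\prod_{c\in\mu}(1-uq^{a'}t^{l'})$ on the right. Extracting coefficients, before or after dividing by $1-u$, gives the following dictionary. Its entries may be used simultaneously at distinct points.
\begin{equation}\label{eq:dict}
[d_\xi]_q\leftrightarrow B_\mu,\qquad
q^{k+\binom k2}\qbinom{d_\xi-1}{k}\leftrightarrow e_k[B_\mu-1],\qquad
(q;q)_{d_\xi-1}\leftrightarrow\Pi_\mu .
\end{equation}
The factor $(1-t)B_\mu$ in \eqref{eq:mac} has a global meaning. Let $\varrho(E,\theta)$ be the number of lines in $H^0(E)$ killed by $\theta$.

\begin{lemma}\label{lem:root}
Suppose that $\Phi$ depends only on the conjugacy classes of $\theta$ at points other than $\xi$. Then $I(\varrho\,\Phi)=(1-t)\,I([d_\xi]_q\Phi)$.
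\end{lemma}

\begin{proof}
The sum $I([d_\xi]_q\Phi)$ counts triples $(E,\theta,\Lambda)$, where $\Lambda$ is a line in $\ker\theta(\xi)$. Such a line is the same as a bundle $E^+\supset E$, with quotient of length one at $\xi$, such that $\theta E^+\subseteq E$.

The bundle $E^+$ fails to be nonpositive exactly when $E^+(-\xi)$ has a nonzero section, that is, when $\Lambda$ is spanned by the value of some $v\in H^0(E)$. Evaluation $H^0(E)\to E_\xi$ is injective, so then $\theta v=0$. These triples therefore contribute $I(\varrho\,\Phi)$.

Each remaining triple amounts to a nonpositive $E^+$, a nilpotent endomorphism of $E^+$, and a hyperplane of $E^+_\xi$ containing the image of that endomorphism at $\xi$. Since $\deg E^+=\deg E+1$, these contribute $t\,I([d_\xi]_q\Phi)$.
\end{proof}

\subsection{Normed modules}

A \emph{normed module} is a free $\F[z]$-module $M$ with a real-valued degree function for which there is a \emph{reduced basis} $(v_i)$, meaning that $\deg\sum f_iv_i=\max_i(\deg f_i+\deg v_i)$. The multiset of the numbers $\deg v_i$ is the \emph{type} of $M$, and it classifies $M$ up to isomorphism. The degree extends to $M\otimes\F(z)$.

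Let $\Hom^{\le}$ denote the homomorphisms that never raise degree, and $\Hom^<$ those that lower the degree of every nonzero element. In reduced bases, the entry of a map in $\Hom^<$ from degree $\pi$ to degree $\pi'$ ranges over a space of dimension $\max(0,\lceil\pi-\pi'\rceil)$.

Let $E'$ be nonpositive of rank $n-1$, let $E=\cO\oplus E'$, and let $F$ be a flag of type $\beta$ in $E_\infty$. We norm $M=\Gamma(\mathbb A^1,E)$ as follows. A section with pole order $a$ at $\infty$ and leading coefficient in $F_\ell\setminus F_{\ell+1}$ has degree $a+1/(\ell+1)$, and we call $\ell$ its \emph{label}.

To find a reduced basis, write $E=\bigoplus\cO(-a_i)$ with $0=a_1\le a_2\le\cdots$, the first summand being the given $\cO$. The flag $F$ is the image of a coordinate flag under a unitriangular matrix $(u_{ij})_{i<j}$, which can be chosen polynomially on each Schubert cell. The matrix $(u_{ij}z^{a_j-a_i})$ is an automorphism of $E$, and it carries the standard basis to a reduced basis $v_1,\dots,v_n$ in which $v_1$ generates $\cO$.

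Give $M'=M/\F[z]v_1$ the quotient norm, so that $M\cong\F[z]v_1\oplus M'$. Then $\Hom^<(M',M)$ is the set of endomorphisms of $E$ that kill $\cO$ and for which $F$ is strict. These are all nilpotent, since their characteristic polynomials are constant on $\mathbb P^1$.

\begin{lemma}\label{lem:hecke}
Let $(v_i)$ be a reduced basis of a normed module $M$, and let $\prec$ be a total order on the indices along which $\deg v_i$ weakly increases. The submodules of codimension $k$ that contain $(z-\xi)M$ form a Grassmannian, whose Schubert cells are indexed by $k$-sets $S$ of indices. The cell of $S$ has dimension $\#\{(j,i):j\in S,\ i\notin S,\ j\prec i\}$. Its points have reduced bases of degrees $\deg v_j+1$ for $j\in S$ and $\deg v_i$ for $i\notin S$, and these bases depend polynomially on the point.
\end{lemma}

\begin{proof}
Row reduction gives the basis consisting of $(z-\xi)v_j$ for $j\in S$ and $v_i+\sum_{j\in S,\,j\prec i}c_{ij}v_j$ for $i\notin S$. It arises from $(v_i)$ by a unitriangular change that does not raise degree, followed by multiplying some vectors by $z-\xi$. Both operations preserve reducedness.
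\end{proof}

Applied to $(z-\xi)^{-1}M$, the lemma also describes the modules between $M$ and $(z-\xi)^{-1}M$. The next lemma is the usual computation for matrices supported on a Ferrers board; compare \cite{Hagrook}.

\begin{lemma}\label{lem:rook}
Let $M_0$ have type $\pi_2^-\le\dots\le\pi_n^-$, and let $M$ have type $\pi_1^+,\dots,\pi_n^+$. Put $k_j=\#\{i:\pi_i^+<\pi_j^-\}$. Then the average of $(q;q)_{\dim\ker\theta(1)}$ over $\theta\in\Hom^<(M_0,M)$ is $\prod_{j=2}^n(1-q^{j-1-k_j})$.
\end{lemma}

\begin{proof}
The columns of $\theta(1)$ are independent and uniformly distributed in nested coordinate subspaces of dimensions $k_2\le\dots\le k_n$. Suppose that the $j-2$ columns before column $j$ have nullity $d$. Column $j$ lies in their span with probability $q^{j-2-d-k_j}$, and in that case $(q;q)_d$ gets multiplied by $1-q^{d+1}$. The expected multiplier is $1-q^{j-1-k_j}$, whatever the value of $d$.
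\end{proof}

\subsection{The formula}

Fix compositions $\beta$ of $n$ and $\nu=(\nu_1,\dots,\nu_s)$ of $m$, and points $\xi_1,\dots,\xi_s\in\F\setminus\{1\}$. Consider the triples $(F,M_\bullet,\theta)$ in which
\begin{itemize}
\item $F$ is a flag of type $\beta$ in $E_\infty$;
\item $M_0\supset M_1\supset\dots\supset M_s=M'$ are submodules of $M'\otimes\F(z)$, and $M_{c-1}/M_c$ has dimension $\nu_c$ and is killed by $z-\xi_c$;
\item $\theta\in\Hom^<(M_0,M)$.
\end{itemize}
Define
\begin{equation}\label{eq:R}
R_{\beta,\nu}(E')=\frac{(-1)^{n-1}q^{m+\eta(\beta)+\eta(\nu)}}{|\Aut E'|\,|\Hom(E',\cO)|}\sum_{(F,M_\bullet,\theta)}(q;q)_{\dim\ker\theta(1)} .
\end{equation}

\begin{proposition}\label{prop:count}
The number $R_{\beta,\nu}(E')$ does not depend on the points $\xi_c$, which need not be distinct. Moreover,
\[
\langle\Delta'_{e_\nu}e_n,e_\beta\rangle=\sum_{E'}t^{-\deg E'}R_{\beta,\nu}(E'),
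\]
summed over the nonpositive bundles $E'$ of rank $n-1$.
\end{proposition}

\begin{proof}
For fixed $F$, Lemma \ref{lem:hecke} shows that the number of chains with $M_0$ of a given type is independent of the $\xi_c$. By Lemma \ref{lem:rook}, the sum over $\theta$ depends only on types. This proves the first claim, so we may take the $\xi_c$ to be distinct. Combining \eqref{eq:mac}, \eqref{eq:dict} and Lemma \ref{lem:root},
\[
\Delta'_{e_\nu}e_n=(-1)^n(1-q)\,q^{m+\eta(\nu)}\,
I\Big(\varrho\cdot(q;q)_{d_1-1}\,S_{\theta(\infty)}[X]\prod_c\qbinom{d_{\xi_c}-1}{\nu_c}\Big).
\]
The factor $\varrho$ chooses a line in $H^0(E)$. This line generates a direct summand $\cO$ of $E$, with nonpositive quotient $E'$. The pair $(E,\cO)$ has $(q-1)|\Aut E'|\,|\Hom(E',\cO)|$ automorphisms.

Now $\theta$ is a map $E'\to E$, and its kernel at a point $\xi$ has dimension $d_\xi-1$. So the $q$-binomial coefficients choose subspaces $U_c\subseteq E'_{\xi_c}$ of dimension $\nu_c$ that are killed by $\theta$. Since the points are distinct, a tuple of subspaces $(U_c)$ is the same as a chain $M_\bullet$, and $\theta$ kills all the $U_c$ exactly when it extends to a map $M_0\to M$. Finally, pair with $e_\beta$ and use \eqref{eq:hall}.
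\end{proof}

\section{The identity $\Delta'_fe_n=\Val_{n,f}$}

A \emph{weak} boxed parking function is defined by allowing $\ell_{i-1}\le\ell_i$ in \eqref{eq:bpf}. Its standardization numbers equal labels \emph{along} the reading order. Its statistics are then defined as in Section 3.1.

\begin{proposition}\label{prop:eval}
If $E'=\bigoplus_{i=2}^n\cO(-a_i)$, then
\[
R_{\beta,\nu}(E')=\sum_{P}\sum_Tq^{\dinv(P)+\inv(T)} .
\]
Here $P$ runs over the weak boxed parking functions with $m$ boxes, labels of content $\beta$ and multiset of areas $\{0,a_2,\dots,a_n\}$, and $T$ runs over the fillings of $P$ of content $\nu$.
\end{proposition}

\begin{proof}
\emph{Step 1: reorganizing the sum.}
The automorphisms of $E$ fixing $v_1$ form a group of order $|\Aut E'|\,|\Hom(E',\cO)|$. The orbit of a flag $F$ is determined by $\pi_1^+=\deg v_1$ and the type of $M'$. Its stabilizer has order $|\Aut M'|\,|\Hom^\le(M',\F[z]v_1)|$.

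Summing over the types of $M'$ with weight $1/|\Aut M'|$ and over chains above $M'$ is the same as summing over the types of $M_0$ with weight $1/|\Aut M_0|$ and over chains below $M_0$. Both count chains up to isomorphism, weighted by the inverse of the number of automorphisms.

We may therefore fix $\pi_1^+$ and a module $M_0$ of type $\pi_2^-\le\dots\le\pi_n^-$, with labels of total content $\beta$. Let $n_y$ be the number of $j\geq 2$ with $\pi_j^-=y$, and call these indices the \emph{class} of $y$. Put $\pi_1^-=-\infty$.

We sort the chains below $M_0$ into cells with Lemma \ref{lem:hecke}. At every step we order the indices by the current degree of $v_j$ minus $j\epsilon$, for a small $\epsilon>0$. Suppose that index $j$ is raised $b_j$ times, so that it ends at degree $\pi_j^+=\pi_j^-+b_j$. We keep the chains for which the numbers $\lfloor\pi_j^+\rfloor$, $j\geq 2$, form the multiset $\{a_2,\dots,a_n\}$.

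Put $p_j^\pm=\pi_j^\pm-j\epsilon$, and give index $j\geq 2$ boxes of heights $p_j^-+1,\dots,p_j^+$. Fill these boxes, from the bottom, with the steps $c$ at which $j$ is raised. For given $(b_j)$, the cells correspond bijectively to the fillings $T$ of content $\nu$.

\emph{Step 2: the powers of $q$.}
Let $\alpha$ count the pairs $(u,i)$, with $u$ a box and $i\ge2$, such that $p_i^->\hgt(u)-1$. By Lemma \ref{lem:hecke}, the dimension of the cell plus $\eta(\nu)$ counts the pairs $(u,i)$ for which the perturbed degree of $i$ just before step $T(u)$ exceeds $\hgt(u)-1$. This happens if $p_i^->\hgt(u)-1$. Otherwise it happens exactly when $i$ has a box $u'$ with $0<\hgt(u)-\hgt(u')<1$ and $T(u')<T(u)$. Hence
\begin{equation}\label{eq:cell}
\dim(\text{cell})+\eta(\nu)=\alpha+\inv(T).
\end{equation}

An entry of $\Hom^\le$ has the same dimension as that of $\Hom^<$, except that it has one more when the labels agree and the source degree is at least the target degree. Also $|GL_k(\F)|=(-1)^kq^{\binom k2}(q;q)_k$. Every pair of indices with equal labels thus supplies one extra factor $q$, and
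\begin{multline}\label{eq:aut}
|\Aut M_0|\,|\Hom^\le(M',\F[z]v_1)|\\
=(-1)^{n-1}q^{\eta(\beta)}\,|\Hom^<(M_0,M_0)|\,|\Hom^<(M',\F[z]v_1)|\prod_y(q;q)_{n_y}.
\end{multline}

Let $\hgt_0(u)$ be the height of $u$ at $\epsilon=0$. We raise degrees one box at a time, using the fact that $\max(0,\lceil x\rceil)-\max(0,\lceil x-1\rceil)$ is $1$ for $x>0$ and $0$ otherwise. This gives
\begin{align*}
\dim\Hom^<(M_0,M')-\dim\Hom^<(M_0,M_0)&=-\#\{(u,i):i\geq 2,\ \pi_i^->\hgt_0(u)-1\},\\
\dim\Hom^<(M_0,\F[z]v_1)-\dim\Hom^<(M',\F[z]v_1)&=-\#\{u:\hgt_0(u)>\pi_1^+\}.
\end{align*}
The second line equals $\#\{u:\hgt(u)<p_1^+\}-m$. For the first, suppose that $\pi_i^-=\hgt_0(u)-1$, where $u$ is a box of index $j$. The pair $(u,i)$ is counted by $\alpha$ exactly when $i<j$. This forces $\pi_i^-=\pi_j^-$, with $u$ the lowest box of $j$. So the first line equals $\tau-\alpha$, where
\[
\tau=\#\{(i,j):2\leq i<j,\ \pi_i^-=\pi_j^-,\ b_j\ge1\}.
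\]

Put $\kappa_y=\#\{i\geq 1:\pi_i^-<y\le\pi_i^+\}$. As $j$ runs through the class of $y$, the exponent $j-1-k_j$ in Lemma \ref{lem:rook} takes the values $\kappa_y,\kappa_y+1,\dots,\kappa_y+n_y-1$. Combining this with \eqref{eq:cell} and \eqref{eq:aut}, we find that the data $(\pi_1^+,M_0,(b_j),T)$ contribute
\begin{equation}\label{eq:contrib}
q^{\inv(T)+\#\{u\,:\,\hgt(u)<p_1^+\}}\cdot q^{\tau}\prod_y\qbinom{\kappa_y+n_y-1}{n_y}
\end{equation}
to $R_{\beta,\nu}(E')$.

\emph{Step 3: ordering the rows.}
This is an insertion argument of schedule type, as in \cite{HS}. Call an ordering of the indices \emph{valid} if it starts with $1$, lists each class in increasing order, and has $\pi_j^-\le\pi_i^+$ whenever $j$ directly follows $i$.

Read index $j$ as the row with area $\lfloor\pi_j^+\rfloor$, the label of $v_j$, and $b_j$ boxes. The valid orderings are then exactly the weak boxed parking functions with the given data. Among rows with equal labels, the reading order is the order of the indices. So the numbers $p_j^+$ have the same integer parts, and the same relative order of fractional parts, as the heights of Section 3.1, and they define the same statistics.

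Let $y$ be the largest class. Deleting it from a valid ordering leaves a valid ordering. Conversely, this class is inserted in runs, each run directly following one of the $\kappa_y$ remaining indices $j$ with $y\le\pi_j^+$. All distributions of its $n_y$ members among these $\kappa_y$ places are valid.

Consider the pairs with $i$ placed before $j$ and $p_j^-<p_i^-<p_j^+$ that involve the class of $y$. In such a pair $i$ must belong to the class. If $j$ does too, the condition says that $b_j\ge1$, and these pairs make up this class's share of $\tau$. If $j$ does not, the condition says that $y\le\pi_j^+$. Each member of the class therefore contributes the number of these $\kappa_y$ indices placed after it, which lies in $\{0,\dots,\kappa_y-1\}$. Summing over all distributions gives $\qbinom{\kappa_y+n_y-1}{n_y}$.

By induction on the number of classes, \eqref{eq:contrib} is the sum of $q^{\dinv(P)+\inv(T)}$ over the valid orderings.
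\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By linearity and the symmetry of $G_P$, we may take $f=e_\nu$. Then $\langle G_P,\omega f\rangle$ is the sum of $q^{\inv(T)}$ over fillings of content $\nu$.

Call $P$ standard if its labels form a permutation, and in that case let $D(P)$ be the set of labels $j$ that are read before $j+1$. If $a_i-b_i=a_{i-1}$, then row $i-1$ is read before row $i$. Hence both standardization rules respect \eqref{eq:bpf}, and both preserve all statistics by definition. The first rule shows that
\[
\Val_{n,f}=\sum_{P\text{ standard}}t^{\area(P)}q^{\dinv(P)}\langle G_P,\omega f\rangle F_{D(P)} .
\]
The second rule is a bijection from the weak boxed parking functions of content $\beta$ to the standard $P$ for which $D(P)$ is $\beta$-full. The theorem now follows from \eqref{eq:super} and Propositions \ref{prop:count} and \ref{prop:eval}.
\end{proof}

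\section{Schur positivity}

Fix $m$ and $E'$. We construct a graded $\Sn n\times\Sn m$-module whose character encodes all the numbers $R_{\beta,\nu}(E')$. Varieties are now complex, cohomology has rational coefficients, and $q$ records half the cohomological degree. We write $\ch$ for the graded Frobenius characteristic, with alphabet $X$ for $\Sn n$ and $W$ for $\Sn m$.

\subsection{Affine pavings}

Write $E'=\bigoplus_a\cO(-a)^{r_a}$ and $L=\prod_aGL_{r_a}$. The group $L$ acts on $E=\cO\oplus E'$, trivially on $\cO$. It is a Levi subgroup of $GL(V)$, where $V$ is the fiber of $E'$ at $z=1$.

For an $L$-variety $Y$, let $H_L^i(Y)=H_c^i(Y\times_L\mathcal E)$. Here $\mathcal E$ is a product of spaces of full rank matrices, large compared with $i$, so that $\mathcal E/L$ is a product of Grassmannians approximating $BL$. Suppose that $Y$ is paved by affine spaces, with cell generating polynomial $C(q)$. The Leray spectral sequence then degenerates for parity reasons. So $H_L(Y)$ lies in even degrees, is free of finite rank over $H^*(BL)$, and has Hilbert series $C(q)/\prod_a(q;q)_{r_a}$.

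Take all $\xi_c=0$. Let $Z_{\beta,\nu,k}$ be the variety of $(F,M_\bullet,\theta,U)$, where $(F,M_\bullet,\theta)$ is as in Section 4.3 and $U\subseteq V$ is a $k$-dimensional subspace killed by $\theta(1)$.

\begin{lemma}\label{lem:pave}
The variety $Z_{\beta,\nu,k}$ is paved by affine spaces, and there is an integer $e$, depending only on $E'$ and $m$, such that
\[
R_{\beta,\nu}(E')=q^{e}\sum_{k=0}^{n-1}(-q)^k\,q^{\eta(\beta)+\eta(\nu)+\binom k2}\,\mathrm{Hilb}\,H_L(Z_{\beta,\nu,k}).
\]
\end{lemma}

\begin{proof}
The subspace $U$ defines one more modification $M_{-1}\supseteq M_0$, at $z=1$, and the condition on $\theta$ becomes $\theta\in\Hom^<(M_{-1},M)$. Stratify first by the Schubert cell of $F$. Then stratify by the cells of Lemma \ref{lem:hecke} for $M_{s-1},\dots,M_0,M_{-1}$ in turn. At each stage we have reduced bases depending polynomially on the point, so the next choice ranges over a trivial Grassmannian bundle. At the end, $\theta$ ranges over a trivial vector bundle. This is an affine paving, and the same cells count the points over $\F_q$.

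Now substitute into \eqref{eq:R} the identity $(q;q)_d=\sum_k(-q)^kq^{\binom k2}\qbinom dk$. The denominator in \eqref{eq:R} is a power of $q$ times $(-1)^{n-1}\prod_a(q;q)_{r_a}$.
\end{proof}

\subsection{Springer actions}

We use the following standard facts (\cite{BM}, and \cite{Lusztig} for the third). Hikita \cite{Hikita} used Springer theory in a related way for $\nabla e_n$. Let $N$ be a nilpotent endomorphism of a vector bundle of rank $d$ on a variety $Z$, and let $\phi:\widetilde Z\to Z$ be the variety of complete stable flags. Then $\Sn d$ acts on $R\phi_*\Q$, compatibly with base change, and:
\begin{enumerate}
\item[(S1)] The invariant part of $R\phi_*\Q$ is $\Q_Z$, and the sign part is $\Q_{\{N=0\}}[-d(d-1)]$.
\item[(S2)] A Young subgroup acts through the Springer actions of the graded pieces, over the corresponding variety of stable partial flags.
\item[(S3)] The first Chern classes $y_1,\dots,y_d$ of the successive quotients of the flag satisfy $\sigma y_i\sigma^{-1}=y_{\sigma(i)}$ for $\sigma\in\Sn d$.
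\end{enumerate}

Let $Z$ be the $L$-variety of pairs $(M_0,\theta)$ of the following kind. The module $M_0\supseteq M'$ has quotient $M_0/M'$ of dimension $m$, killed by a power of $z$. The map $\theta$ is a nilpotent endomorphism of $E$ that kills $\cO$ and extends to $M_0\to M$. Write $\theta(1)|_V=\bar\theta+\psi$, with $\bar\theta\in\mathrm{End}(V)$ and $\psi:V\to\cO_1=\mathbb C$.

There are three nilpotent endomorphisms over $Z$: the map $\theta(\infty)$ on $E_\infty$, multiplication by $z$ on $M_0/M'$, and $\bar\theta$ on $V$. Let $Y\to Z$ parametrize a complete stable flag for each of them. Denote the third flag by $U_1\subset\dots\subset U_{n-1}=V$, and put $y_i=c_1(U_i/U_{i-1})$. Let $Y_k\subseteq Y$ be the locus where $\psi(U_k)=0$, so that $Y_0=Y$.

The group $\Sn n\times\Sn m\times\Sn{n-1}$ acts on $H_L(Y)$. The locus $Y_k$ is defined by a condition on $(\theta,U_k)$ alone, so by (S2) the group $\Sn n\times\Sn m\times\Sn k\times\Sn{n-1-k}$ acts on $H_L(Y_k)$. Let $C_k\subseteq H_L(Y_k)$ be the part on which $\Sn k$ acts by sign and $\Sn{n-1-k}$ acts trivially.

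By (S1) and (S2), the part of $C_k$ on which $\Sn\beta\times\Sn\nu$ acts by sign is $H_L(Z_{\beta,\nu,k})$, shifted up by $2\big(\eta(\beta)+\eta(\nu)+\binom k2\big)$. Taking $\beta=1^n$ and $\nu=1^m$ shows that $C_k$ is even, and free of finite rank over $H^*(BL)$. Lemma \ref{lem:pave} now reads
\begin{equation}\label{eq:euler}
R_{\beta,\nu}(E')=q^{e}\Big\langle\sum_{k=0}^{n-1}(-q)^k\,\ch\,C_k,\ e_\beta[X]e_\nu[W]\Big\rangle .
\end{equation}

\subsection{Removing the signs}

The complex in the next proof is modeled on the complex of logarithmic derivations of Solomon and Terao \cite{ST}.

\begin{proposition}\label{prop:koszul}
The sum $\sum_k(-q)^k\,\ch\,C_k$ is the characteristic of a finite-dimensional graded $\Sn n\times\Sn m$-module.
\end{proposition}

\begin{proof}
Let $A=\Q[y_1,\dots,y_{n-1}]^{\Sn{n-1}}=H^*(BGL(V))$, a polynomial ring in $n-1$ variables. It acts through $H^*(BL)$, which is free of finite rank over $A$. So each $C_k$ is free of finite rank over $A$.

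The locus $Y_k$ is the zero set of the section $\psi$ of $U_k^*$. Cup product with the pullback of the Thom class defines a $\Q[y]$-linear Gysin map
\[
g_k:H_L^i(Y_k)\to H_L^{i+2k}(Y).
\]
This class is pulled back from the variety of $(M_0,\theta,U_k)$, so $g_k$ commutes with $\Sn n\times\Sn m\times\Sn k\times\Sn{n-1-k}$. Let $J_k$ be the image of $g_k$.

The map $g_k$ is injective on $C_k$. Indeed, applying $g_k$, restricting to $Y_k$, and multiplying by $y_{k+1}\cdots y_{n-1}$ amounts to multiplication by $\pm y_1\cdots y_{n-1}$, which is a nonzero element of $A$.

Inside $Y_{k-1}$, the locus $Y_k$ is the zero set of a section of $(U_k/U_{k-1})^*$. Let $\gamma_k$ be the corresponding Gysin map. Thom classes are multiplicative, so $g_k=g_{k-1}\gamma_k$. Also, restriction to $Y_k$ followed by $\gamma_k$ is multiplication by $-y_k$. Hence
\[
J_k\subseteq J_{k-1},\qquad y_kJ_{k-1}\subseteq J_k .
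\]
For a $k$-subset $S\subseteq[n-1]$, put $J_S=\sigma J_k$, where $\sigma\in\Sn{n-1}$ is any permutation with $\sigma[k]=S$. By (S3),
\begin{equation}\label{eq:J}
J_S\subseteq J_{S\setminus i},\qquad y_iJ_{S\setminus i}\subseteq J_S\qquad(i\in S).
\end{equation}

Let $\zeta_1,\dots,\zeta_{n-1}$ be anticommuting variables of degree $0$, permuted by $\Sn{n-1}$, and put $\zeta_S=\prod_{i\in S}\zeta_i$. Define
\[
K_k=\Big(\bigoplus_{|S|=k}J_S\otimes\zeta_S\Big)^{\Sn{n-1}} .
\]
By Frobenius reciprocity, $K_k\cong g_k(C_k)$. So $K_k$ is free over $A$, and $\ch\,K_k=q^k\,\ch\,C_k$. By \eqref{eq:J}, the operators
\[
\partial=\sum_i\frac{\partial}{\partial\zeta_i},\qquad \delta_j=\sum_iy_i^j\zeta_i\quad(j\ge1)
\]
preserve $\bigoplus_kK_k$. The operator $\partial$ is $A$-linear, preserves degree, commutes with $\Sn n\times\Sn m$, and squares to zero. Furthermore,
\[
\partial\delta_j+\delta_j\partial=y_1^j+\dots+y_{n-1}^j .
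\]
These power sums generate the maximal graded ideal of $A$. The homology of the complex
\[
0\to K_{n-1}\xrightarrow{\ \partial\ }K_{n-2}\to\dots\to K_0\to0
\]
is finitely generated and killed by this ideal, so it is finite-dimensional.

The acyclicity lemma of Peskine and Szpiro \cite[Lemme I.1.8]{PS} implies the following: over a polynomial ring in $d$ variables, a graded complex of finite free modules in positions $0,\dots,d$ with finite-dimensional homology is exact in all positive positions. Taking $d=n-1$, we conclude that $\sum_k(-1)^k\ch\,K_k=\ch(K_0/\partial K_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schur}]
Let $m=|\lambda|$. Compare \eqref{eq:euler} with Proposition \ref{prop:eval}, and apply \eqref{eq:super} as in the proof of Theorem \ref{thm:main}. This gives
\[
\sum_Pq^{\dinv(P)}X^P\,\omega G_P[W]=q^{e}\,\ch(K_0/\partial K_1),
\]
where $P$ runs over the elements of $\BPF_{n,m}$ with multiset of areas $\{0,a_2,\dots,a_n\}$, and $E'=\bigoplus_{i\geq 2}\cO(-a_i)$. The right side is a nonnegative integer combination of the terms $q^is_\mu[X]s_\kappa[W]$, and the left side is polynomial in $q$. Pairing with $s_\lambda[W]$ proves the last assertion of the theorem. Only finitely many multisets of areas occur, since $a_i\le m$. Summing over them and applying Theorem \ref{thm:main} proves the assertion for $\Delta'_{s_\lambda}e_n$. The assertion for $\Delta_{s_\lambda}e_n$ follows from \eqref{eq:unprime}.
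\end{proof}

\section{Conclusion and future directions}

Theorems \ref{thm:main} and \ref{thm:schur} give a valley formula for $\Delta'_fe_n$ for every $f$, and show that $\Delta'_fe_n$ is Schur positive whenever $f$ is. Several combinatorial questions remain.

Theorem \ref{thm:known} and Corollary \ref{cor:special}(b) are two expansions of the same symmetric function, so they are equal.

\begin{problem}
Find a weight-preserving bijection between valley-decorated parking functions with blank valleys and the filled boxed parking functions of Corollary \ref{cor:special}(b).
\end{problem}

Our proof of Schur positivity exhibits the coefficients as multiplicities in a module, but it gives no rule for them.

\begin{problem}
Give a combinatorial interpretation of $\langle\Delta'_{s_\lambda}e_n,s_\mu\rangle$.
\end{problem}

Since $\Delta'_fe_n$ is symmetric in $q$ and $t$ when $f$ has rational coefficients, so is $\Val_{n,f}$.

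\begin{problem}
Prove combinatorially that $\Val_{n,f}[X;q,t]=\Val_{n,f}[X;t,q]$ for such $f$.
\end{problem}

\end{document}
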